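# Strongly positive classes need not be pseudoeffective

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that on a complex abelian variety every algebraic class represented by a strongly positive form is pseudoeffective. We disprove this in every dimension g ≥ 4 and every codimension 2 ≤ k ≤ g−2. We also disprove the conjecture of Debarre, Jiang and Voisin on weakly pseudoeffective classes. We then decide the first conjecture for all abelian fourfolds outside one family of Weil type, and compute the cone of surfaces exactly in many cases. The guiding tool is the semilinear Hodge operator of Kramer and Stroppel, applied to the first cohomology.

## 1. Introduction

Let A be a complex abelian variety of dimension g. We identify cohomology classes with translation-invariant forms. Let Nᵏ(A) be the real span of the classes of subvarieties of codimension k, and let Psefᵏ(A) be the closed convex cone they generate.

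A (k,k)-form is *strongly positive* if it is a sum of forms $i\ell_1\bar\ell_1\cdots i\ell_k\bar\ell_k$ with the $\ell_j$ of type (1,0). It is *strictly* strongly positive if it lies in the interior of this cone. Let Strongᵏ(A) be the cone of strongly positive classes in Nᵏ(A). It contains Psefᵏ(A).

**Conjecture 1.** Psefᵏ(A) = Strongᵏ(A) for all A and k.

This is stated in [Re, Conjecture 1.4], as a special case of a conjecture of Harvey and Knapp [HK] refined by Lawson [La].

On any projective manifold, Debarre, Jiang and Voisin call a class *weakly pseudoeffective* if it is a limit of cycle classes that contain positive currents. They note that it is unknown, outside the divisor case, whether such classes are pseudoeffective. They propose the following conjecture, and show that it implies the generalized Hodge conjecture in coniveau one for varieties without holomorphic forms.

**Conjecture 2** ([DJV, Conjecture 1.3]). Let φ: X → Y be a morphism of projective manifolds. Every weakly pseudoeffective class α with φ⁎α = 0 is a real linear combination of classes of subvarieties contracted by φ.

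### Previous results

Debarre, Ein, Lazarsfeld and Voisin [DELV] established Conjecture 1 in the following cases:

- k = 1 and k = g−1, hence all cases with g ≤ 3;
- powers of one elliptic curve with complex multiplication (CM);
- cycles of dimension or codimension two on the square of a very general principally polarized abelian variety.

Rempel [Re] obtained further results on powers of very general abelian varieties.

Babaee and Huh [BH] disproved Demailly's stronger conjecture that strongly positive closed *currents* with rational class are limits of effective cycles. Their example lives on a toric fourfold. It uses the extremality of one particular current, and gives no obstruction to the pseudoeffectivity of its class.

### New results

Let E and E′ be non-isogenous CM elliptic curves.

**Theorem A.** *Let g ≥ 4 and 2 ≤ k ≤ g−2, and let B be any abelian variety of dimension g−4. Then E² × E′² × B carries an algebraic cycle of codimension k whose class is strictly strongly positive but not pseudoeffective.*

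**Theorem B.** *Conjecture 2 is false for the first projection (E×E′)² → E×E′.*

For fourfolds we can say much more. Write End⁰ = End ⊗ ℚ. A Hodge class is *exceptional* if it is not a polynomial in divisor classes. By Moonen and Zarhin [MZ, Theorem 0.1 and §2], a fourfold A has exceptional classes exactly in the following cases, up to isogeny. Here K is an imaginary quadratic field acting on H^{1,0}(A) with multiplicities (2,2).

- **Type C.** A is simple, or is the product of an elliptic curve and a simple threefold. End⁰(A) is commutative of degree 8 and contains such a field K.
- **Type Q.** A is simple and End⁰(A) is a definite quaternion algebra over ℚ.
- **Type W.** A is simple with End⁰(A) = K, or is the product of an elliptic curve and a simple threefold with End⁰(A) = K × K.

We need one more type, which has no exceptional classes.

- **Type S.** A = S × S, where S is a simple CM surface or a product of two non-isogenous CM elliptic curves.

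Split Weil structures are defined in §2.

**Theorem C.** *Let A be an abelian fourfold.*

1. *If A has type S, C or Q, then Psef²(A) ≠ Strong²(A).*
2. *If A has none of the types S, C, Q, W, then Psef²(A) = Strong²(A).*
3. *Equality also holds if A has type W and has a split Weil structure over ℚ(i) or ℚ(√−3).*

In particular, there are simple counterexamples, and counterexamples without complex multiplication.

Let T ⊂ H²(A,ℚ) be the transcendental part, that is, the sub-Hodge structure complementary to the divisor classes. Put

$$\mathcal H(A)=\Big\{\alpha\in \mathrm{Strong}^2(A):\ \int_A\alpha\beta\bar\beta\le 0\ \text{ for all }\beta\in T^{1,1}\Big\}.$$

**Theorem D.** *For every abelian fourfold, Psef²(A) ⊂ 𝓗(A). Equality holds if A has no exceptional classes. It also holds if A has a split Weil structure over K = ℚ(i) or ℚ(√−3). Every fourfold of type C with one of these two fields has such a structure.*

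For example, the Jacobian of y² = x⁹−1 has type C with K = ℚ(√−3). Formulas (5) and (6) below give both of its cones explicitly.

We do not decide Conjecture 1 for the remaining fourfolds of type W. Theorem B does not affect the conjectures of [DJV] about classes that are actually pseudoeffective.

### Method

Kramer and Stroppel [KS] attach to a four-dimensional hermitian space a semilinear Hodge operator J on its exterior square, by comparing the induced hermitian form with the Pfaffian. The operator exchanges complementary coordinate planes, and its square is the discriminant.

A Weil class on an abelian fourfold defines such an operator. The three pairs of complementary planes give three inequalities for effective classes. Positivity of forms accounts for only one of them. The other two come from the Hodge index theorem, which was also the obstruction in [BH]. On transcendental classes that theorem is linear in the cycle, so it passes to the whole pseudoeffective cone. The inequalities are then shown to be sharp using surfaces for which J² = 1.

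## 2. The Hodge operator and three inequalities

We use these standard facts [DELV, §1]. The cone Psef¹(A) consists of the semipositive classes in N¹(A). Products of pseudoeffective classes are pseudoeffective. All the cones above are invariant under isogeny, and hence, by density, under (End(A)⊗ℝ)^×.

### Coordinates

Let A be a fourfold with linear coordinates z₁,…,z₄. We omit wedge signs and put

$$dz_{jk}=dz_jdz_k,\qquad e_j=i\,dz_jd\bar z_j,\qquad e_{jk}=e_je_k=dz_{jk}\overline{dz_{jk}},$$

$$(u_1,u_2,u_3,u_4)=(dz_1,dz_2,d\bar z_3,d\bar z_4),\qquad u_{jk}=u_ju_k,\qquad \Omega=u_1u_2u_3u_4 .$$

Rescale the integral so that $\int e_1e_2e_3e_4=\int\Omega\bar\Omega=1$. For a real (2,2)-class α, let $d_{jk}$ and $w$ be the coefficients of $e_{jk}$ and Ω in its monomial expansion. If {j,k,l,m} = {1,2,3,4}, then

$$d_{lm}=\int\alpha\, e_{jk},\qquad w=\int\alpha\,\bar\Omega .$$

Let (jk|lm) be one of (12|34), (13|24), (14|23), and let $\beta=a\,u_{jk}+b\,\bar u_{lm}$. Expanding gives

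$$\int\alpha\beta\bar\beta=\varepsilon\big(d_{lm}|a|^2+d_{jk}|b|^2\big)\pm2\,\mathrm{Re}(w\bar ab).\tag{1}$$

For (12|34), β has type (2,0) and ε = 1. For the other two pairs, β has type (1,1) and ε = −1. The sign ± depends only on the pair.

### Weil structures

A *Weil structure* on A consists of an imaginary quadratic field K ⊂ End⁰(A) acting with multiplicities (2,2), and a polarization θ with $x^*\theta=x\bar x\,\theta$ for x ∈ K. The polarization defines a K-hermitian form h of signature (2,2) on H₁(A,ℚ). The structure is *split* if det h is a norm from K.

Coordinates are *adapted* if θ = Σeⱼ and U = ⟨u₁,…,u₄⟩ is an eigenspace of K. The real *Weil classes* are then

$$\omega=w\Omega+\bar w\bar\Omega,\qquad w\in\mathbb C .$$

They form a plane defined over ℚ. They are algebraic by Markman's theorem [Ma]. In types C, Q and W, the Hodge classes in H⁴ are spanned by products of divisors and by Weil classes; in type Q one takes all quadratic subfields K [MZ, Theorem 0.1]. Theorems A and B use neither of these two results.

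Let $W=\bigwedge^2_KH^1(A,\mathbb Q)$. This is the sub-Hodge structure of H² with complexification $\bigwedge^2U\oplus\bigwedge^2\bar U$. Define an operator $J_\omega$ on $W_{\mathbb C}$ by

$$\int\omega\,xy=\int\tfrac{\theta^2}{2}\,(J_\omega x)\,y .$$

The pairing on the left is the Pfaffian, and the one on the right comes from h. So $J_\omega$ is, up to a scalar, the Hodge operator of [KS, 1.4]. Explicitly, $J_\omega u_{jk}=\pm\bar w\,\bar u_{lm}$. Thus the three planes used in (1) are $J_\omega$-stable, and

$$J_\omega^2=\delta(\omega)\,\mathrm{id},\qquad \delta(\omega)=|w|^2=12\,\frac{\int\omega^2}{\int\theta^4}.\tag{2}$$

The last expression shows that δ(ω) is constant under deformation. As in [KS, 1.10], for a nonzero rational Weil class we have

$$\delta(\omega)\equiv\det h \pmod{N_{K/\mathbb Q}(K^\times)}.\tag{3}$$

To check this, write K = ℚ(κ) with κ² ∈ ℚ. Choose a K-rational basis vⱼ of U with $\theta=\kappa\sum a_jv_j\bar v_j$ and aⱼ ∈ ℚ. If $\omega=c\,v_1v_2v_3v_4+\text{c.c.}$ with c ∈ K, then $\delta(\omega)=c\bar c/(\kappa^4a_1a_2a_3a_4)$.

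### The inequalities

**Lemma 2.1.** *Let X be a projective manifold and T ⊂ H²(X,ℚ) a sub-Hodge structure without nonzero Hodge classes. If β ∈ T^{1,1} and α is a pseudoeffective class of dimension two, then $\int\alpha\beta\bar\beta\le0$.*

*Proof.* By linearity and continuity we may assume that α is the class of an irreducible surface. Let f: Z → X be a resolution of it, and let H be an ample class on Z.

The map $x\mapsto\int_Z f^*x\cdot H$ is a morphism of Hodge structures T → ℚ(−1). It is zero, because T is semisimple and has no Hodge classes. So $f^*\beta$ is a primitive (1,1)-class, and the Hodge index theorem gives $\int_Z f^*(\beta\bar\beta)\le0$. ∎

This proves the inclusion Psef²(A) ⊂ 𝓗(A) in Theorem D.

**Proposition 2.2.** *Let A be an abelian fourfold with any linear coordinates.*

- *If α is strongly positive, then all $d_{jk}\ge0$ and $|w|^2\le d_{12}d_{34}$.*
- *If α ∈ 𝓗(A) and $u_{13},u_{24}\in T_{\mathbb C}$, then $|w|^2\le d_{13}d_{24}$.*
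- *If α ∈ 𝓗(A) and $u_{14},u_{23}\in T_{\mathbb C}$, then $|w|^2\le d_{14}d_{23}$.*

*Proof.* A strongly positive α satisfies $\int\alpha\beta\bar\beta\ge0$ for every (2,0)-form β. This gives $d_{jk}\ge 0$. In each of the three cases, the hermitian form (1) in (a,b) is semidefinite, so its determinant is nonnegative. ∎

## 3. Counterexamples

### Types S and C

In both types End⁰(A) contains a commutative semisimple algebra L of degree 8. In type S we take L = End⁰(S) × End⁰(S). Choose coordinates that diagonalize L, ordered as follows.

- In type C, ⟨u₁,…,u₄⟩ is an eigenspace of K.
- In type S, (z₁,z₃) are coordinates on the first factor, and (z₄,z₂) are the same coordinates on the second.

The group (L⊗ℝ)^× = (ℂ^×)⁴ acts on the monomials of degree two in the $dz_j,d\bar z_j$ by distinct characters. Hence N¹(A)⊗ℂ and $T_{\mathbb C}$ are spanned by complementary sets of monomials. Each eⱼ occurs in an ample class, so each eⱼ lies in N¹(A).

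In type C the Picard number is 4. So all other monomials lie in $T_{\mathbb C}$. Also Ω ∈ N²(A)⊗ℂ, because Weil classes are algebraic.

In type S the Picard number is 8. Pulling back divisor classes by the addition map S × S → S shows that u₁₄, u₂₃ and their conjugates lie in N¹(A)⊗ℂ. These and the eⱼ give eight monomials, so all the others lie in $T_{\mathbb C}$. Here Ω = u₁₄u₂₃ is a product of complex divisor classes.

In both types, therefore, $u_{13},u_{24}\in T_{\mathbb C}$, and N²(A) contains

$$\alpha_0=e_{12}+e_{34}+e_{14}+e_{23}+\Omega+\bar\Omega .$$

This class is strongly positive. Indeed,

$$\alpha_0=\frac13\sum_{\zeta^3=1}\xi_\zeta\bar\xi_\zeta,\qquad \xi_\zeta=(dz_1+\zeta dz_3)(dz_2+\bar\zeta dz_4)=dz_{12}+dz_{34}+\bar\zeta dz_{14}-\zeta dz_{23}.$$

But α₀ has w = 1 and d₁₃ = d₂₄ = 0. By Proposition 2.2 it is not pseudoeffective. This proves Theorem C(1) for types S and C.

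**Proof of Theorem A.** Let A = (E×E′)² and X = A × B, and let H be the pullback of an ample class on B. By (1), there is a transcendental (1,1)-class β on A with $\int\alpha_0\beta\bar\beta>0$.

The linear function
$$\gamma\mapsto\int_X\gamma\,H^{g-2-k}\beta\bar\beta$$
is nonpositive on Psefᵏ(X) by Lemma 2.1. It is positive on the strongly positive class $\alpha_0H^{k-2}$.

Let θ be ample on X. The form θᵏ is strictly strongly positive, being the average of the unit generators of the cone, up to a positive factor. So for small ϵ > 0 the class $\alpha_0H^{k-2}+\epsilon\theta^k$ is strictly strongly positive and not pseudoeffective. Both conditions are open in Nᵏ(X). Choose a nearby rational class and clear denominators. ∎

**Proof of Theorem B.** The class α₀ is a limit of strongly positive rational cycle classes, as we have just seen. The form e₁₃ is the pullback of a volume form under the first projection φ. Since $\int\alpha_0e_{13}=0$, we have φ⁎α₀ = 0.

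If a surface Z is contracted by φ, then its class has $d_{24}=\int_Ze_{13}=0$. By Proposition 2.2 it has w = 0. Hence w vanishes on the span of the contracted surfaces, whereas w = 1 for α₀. ∎

### Type Q

Let D = End⁰(A). Here N¹(A) = ℝθ, and the group SU(2) of norm-one elements of D⊗ℝ preserves θ. As a representation of this group, H^{1,0} is an orthogonal sum of two standard representations.

Fix a quadratic subfield K ⊂ D. We can choose adapted coordinates in which (dz₁,dz₃) and (dz₂,dz₄) transform by the same matrices. Since θ ∉ W, we have W ⊂ T. So all of Proposition 2.2 applies.

Consider the following unitary basis of H^{2,0}:

$$\xi_1=\tfrac{dz_{12}+dz_{34}}{\sqrt2},\qquad \xi_2=\tfrac{i(dz_{12}-dz_{34})}{\sqrt2},\qquad \xi_3=\tfrac{i(dz_{14}-dz_{23})}{\sqrt2},$$

$$\eta_1=\tfrac{dz_{13}+dz_{24}}{\sqrt2},\qquad \eta_2=\tfrac{i(dz_{13}-dz_{24})}{\sqrt2},\qquad \eta_3=\tfrac{i(dz_{14}+dz_{23})}{\sqrt2}.$$

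Distinct basis vectors have product zero, and $\xi_a^2=-\eta_b^2=dz_1dz_2dz_3dz_4$. The group SU(2) fixes the $\eta_b$. On the span of the $\xi_a$ it acts nontrivially and preserves both the hermitian form and the wedge product. It therefore acts on the $\xi_a$ through the full real group SO(3).

We have $\Omega+\bar\Omega=\xi_1\bar\xi_1-\xi_2\bar\xi_2$. The orbit of this class spans the Weil classes of all quadratic subfields of D, because these fields become conjugate over ℝ. Hence N²(A) consists of the classes

$$\alpha(t,M)=t\,\tfrac{\theta^2}{2}+\sum_{a,b}M_{ab}\,\xi_a\bar\xi_b ,$$

with t real and M real, symmetric and traceless. Using SO(3), assume M = diag(m₁,m₂,m₃). Then

$$\alpha(t,M)=\sum_a(t+m_a)\xi_a\bar\xi_a+t\sum_b\eta_b\bar\eta_b=\frac16\sum_{a,b,\pm}(t+m_a)(\xi_a\pm\eta_b)\overline{(\xi_a\pm\eta_b)} .$$

Each $\xi_a\pm\eta_b$ has square zero, so it is decomposable. Thus α(t,M) is strongly positive if all $m_a\ge-t$. The middle expression shows that this condition is also necessary.

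Now suppose α(t,M) ∈ 𝓗(A). We have w = (m₁−m₂)/2 and d₁₄ = d₂₃ = t + m₃/2. Proposition 2.2 gives m₁ − m₂ ≤ 2t + m₃, that is, m₁ ≤ t. Permuting the eigenvalues, we obtain

$$\alpha(t,M)\in\mathcal H(A)\ \Longrightarrow\ -t\le m_a\le t\quad(a=1,2,3).\tag{4}$$

So α(1, diag(2,−1,−1)) is strongly positive and not pseudoeffective. This completes the proof of Theorem C(1).

## 4. Effective classes with J² = 1

**Proposition 4.1.** *Let A have a split Weil structure over K = ℚ(i) or ℚ(√−3). In adapted coordinates, $\theta^2/2+w\Omega+\bar w\bar\Omega$ is pseudoeffective whenever |w| ≤ 1.*

We use the cycles of Schoen [S1] and show that a holomorphic 2-form vanishes on them. For ℚ(√−3), surfaces with this property were also constructed by deformation in [S2]; see [vG2] for their class.

Let m = 3 or 4, so that K = ℚ(μₘ). Let C be a smooth plane quartic. Let π: C̃ → C be the étale cyclic cover defined by a line bundle 𝓛 of order m.

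The eigenspaces of holomorphic 1-forms on C̃ are $H_j=H^0(C,K_C\otimes\mathcal L^j)$. We have dim H₀ = 3 and dim H₁ = dim H₋₁ = 2. Let P be the quotient of the Jacobian of C̃ with H^{1,0}(P) = H₁ ⊕ H₋₁. A μₘ-invariant polarization gives P a Weil structure over K. Choose bases φ₁, φ₂ of H₁ and φ₃, φ₄ of H₋₁.

**Lemma 4.2.** *There are a surface Z ⊂ P and a constant c′ such that φ₁φ₂ − c′φ₃φ₄ vanishes on the smooth locus of Z.*

*Proof.* Let R ⊂ |K_C| ≅ ℙ² be the set of reduced divisors. Its complement is the dual curve of C, which is irreducible. Therefore every nowhere vanishing regular function on R is constant. The surface

$$Y=\Big\{(y_1,\dots,y_4)\in\tilde C^4:\ \sum\pi(y_a)\in R\Big\}$$

is finite and étale over R. Summing Abel–Jacobi images gives a map f: Y → P.

*Three planes.* Fix y ∈ Y, and choose s ∈ H₀ with divisor Σπ(yₐ). At each π(yₐ), choose a local coordinate tₐ with $s=(t_a+O(t_a^2))\,dt_a$. This determines the tangent vector ∂/∂tₐ up to sign. Use these vectors to identify $T_y\tilde C^4$ and its dual with ℂ⁴, equipped with the standard bilinear form ⟨ , ⟩.

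For a 1-form φ on C̃, let v(φ) ∈ ℂ⁴ be its vector of values at the yₐ. The kernel of v on Hⱼ is isomorphic to H⁰(𝓛ʲ). So Fⱼ = v(Hⱼ) is a plane for j = 0, ±1.

For φ ∈ Hⱼ and ψ ∈ H₋ⱼ, the quotient φψ/s is a meromorphic 1-form on C. The residue theorem gives ⟨v(φ),v(ψ)⟩ = 0. Hence

$$F_{-1}=F_1^\perp,\qquad F_0=F_0^\perp .$$

By Abel's theorem, F₀ annihilates $T_yY$. So $T_yY=F_0$.

*The Hodge operator.* Let ∗ be the Hodge operator of ⟨ , ⟩ on ⋀²ℂ⁴. It is an isometric involution that sends the line ⋀²F to the line ⋀²F^⊥ for every plane F (compare [KS, 6.2]). Let τ span ⋀²F₀, and put vᵢ = v(φᵢ). Then

$$*\tau=\pm\tau,\qquad *(v_1\wedge v_2)=c\,v_3\wedge v_4$$

for some c ≠ 0. It follows that

$$f^*(\varphi_1\varphi_2)(\tau)=\langle v_1\wedge v_2,\tau\rangle=\pm c\,\langle v_3\wedge v_4,\tau\rangle=\pm c\,f^*(\varphi_3\varphi_4)(\tau).$$

*The factor c takes finitely many values.* Rescaling s does not change c. Permuting the yₐ, or changing the sign of some ∂/∂tₐ, changes at most the sign of c. Moving one yₐ in its fibre multiplies the a-th coordinate of v₁, v₂ by some ζ ∈ μₘ and that of v₃, v₄ by ζ⁻¹. This multiplies c by ζ.

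So $c^{2m}$ descends to a nowhere vanishing regular function on R, and is constant. Hence on each irreducible component of Y we have $f^*(\varphi_1\varphi_2-c'\varphi_3\varphi_4)=0$ for some constant c′.

*Some component maps onto a surface.* Let $p_{ab}$ and $\tau_{ab}$ be the coordinates of v₁∧v₂ and τ. All $\tau_{ab}$ are nonzero, because K_C separates points. Moving y by (ζ₁,…,ζ₄) ∈ μₘ⁴ replaces ⟨v₁∧v₂,τ⟩ by

$$\sum_{a<b}\zeta_a\zeta_b\,p_{ab}\tau_{ab}.$$

The six characters $\zeta_a\zeta_b$ are distinct, so this sum is not always zero. Thus f has rank two at some point. Let Z be the closure of the image of the component through that point. ∎

We use two standard facts, due to Weil [We] (see [vG1, §§5–6]).

- The Weil structures with given K and given class of det h are, up to isogeny, the members of one algebraic family over a connected smooth four-dimensional base 𝓜. We take 𝓜 to be the quotient of the period domain by a torsion-free arithmetic subgroup of SU(h). Then θ and the Weil classes are monodromy invariant.
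- On a very general member, the Hodge classes in H⁴ are spanned by θ² and the Weil classes.

The next lemma is known (see [S1]). We include the short proof.

**Lemma 4.3.** *As (C,𝓛) varies, the varieties P cover a nonempty open subset of the base of their family.*

*Proof.* The codifferential of the period map is the multiplication H₁ ⊗ H₋₁ → H⁰(C,2K_C). We show that it is injective for general C.

Suppose x is a base point of the pencil H₁. Riemann–Roch gives 𝓛 ≅ 𝒪(x−x′) with x′ ≠ x. Then C has a map of degree m to ℙ¹ that is totally ramified at x and x′, and has at most six other branch points. Such curves depend on at most five parameters, while curves of genus three depend on six.

So H₁ has no base point for general C. By the base-point-free pencil trick, the kernel of the multiplication is H⁰(𝓛⁻²) = 0. ∎

**Proof of Proposition 4.1.** Suppose that P is very general in its family. The surface of Lemma 4.2 then has class

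$$[Z]=t\,\theta^2/2+\omega,$$

with ω a rational Weil class. We have t > 0, since ωθ = 0 and Z·θ² > 0.

For the pair (12|34), the form (1) is semipositive. By Lemma 4.2 it has a nonzero null vector. So its determinant vanishes, which means δ(ω) = t². In other words, $J_{\omega/t}^2=1$. By (3), det h is a norm. So P belongs to the split family.

There are countably many rational classes tθ²/2 + ω with t > 0 and δ(ω) = t². For each of them, the locus in 𝓜 where it is the class of an effective cycle is Zariski closed, by properness of the relative Chow variety. By Lemma 4.3, these loci cover the very general points of a nonempty open set. By Baire's theorem, one of them is all of 𝓜.

By (2), the variety A therefore has a pseudoeffective class $\theta^2/2+w\Omega+\bar w\bar\Omega$ with |w| = 1. Pulling back by x ∈ K^× and rescaling multiplies w by $(x/\bar x)^2$. These factors are dense in the unit circle. Closedness and convexity finish the proof. ∎

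## 5. Exact cones in the presence of exceptional classes

**Lemma 5.1.** *If A has type C, or is a non-simple fourfold of type W, then some polarization makes the Weil structure split.*

*Proof.* We have det h > 0. If A has an elliptic factor, rescaling the polarization on that factor multiplies det h by an arbitrary positive rational number.

Otherwise End⁰(A) = L = KF, with F a totally real quartic field. Twisting the polarization by a totally positive f ∈ F multiplies det h by $N_{F/\mathbb Q}(f)$. Let Σ be the set of primes at which det h is not a local norm from K = ℚ(κ). It is finite, and has even cardinality by Hilbert reciprocity.

Above each p ∈ Σ there is a place of F that does not split in L. Otherwise L⊗ℚₚ would contain an idempotent e with ē = 1−e. Its image would be a totally isotropic plane for h, and det h would be a local norm.

Choose one such place above each p ∈ Σ. By [OM, 71:19 and 71:19a], there is f ∈ F^× whose Hilbert symbol $(f,\kappa^2)_v$ is −1 exactly at these places. In particular, f is totally positive. Since

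$$(N_{F/\mathbb Q}f,\kappa^2)_p=\prod_{v\mid p}(f,\kappa^2)_v,$$

the number $N_{F/\mathbb Q}(f)\det h$ is a norm everywhere locally. By Hasse's norm theorem it is a norm. ∎

For the rest of this section, A has a split Weil structure over ℚ(i) or ℚ(√−3), and the coordinates are adapted to it.

### Type C

In the coordinates of §3, the space N²(A) consists of the classes

$$\alpha=\sum d_{jk}e_{jk}+w\Omega+\bar w\bar\Omega .$$

When all $d_{jk}\ge0$, put $p=\sqrt{d_{12}d_{34}}$, $q=\sqrt{d_{13}d_{24}}$ and $r=\sqrt{d_{14}d_{23}}$. We claim that

$$\mathrm{Psef}^2(A)=\mathcal H(A)=\{d_{jk}\ge0,\ |w|\le\min(p,q,r)\},\tag{5}$$

$$\mathrm{Strong}^2(A)=\{d_{jk}\ge0,\ |w|\le\min(p,\,q+r)\}.\tag{6}$$

*Proof of (5).* The inequalities hold on 𝓗(A) by Proposition 2.2. Conversely, suppose that α satisfies them. The classes $e_{jk}$ are pseudoeffective. So we may assume w ≠ 0 and, after decreasing d₁₂, d₁₃ and d₁₄, that p = q = r = |w|.

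Put $s_1=\sqrt{d_{12}d_{13}/d_{23}}$ and $s_j=d_{1j}/s_1$ for j > 1. Then $d_{jk}=s_js_k$ for all j < k, and $|w|^2=s_1s_2s_3s_4$. So α is the image of a class from Proposition 4.1 under $z_j\mapsto\sqrt{s_j}\,z_j$. This map lies in (L⊗ℝ)^×, so α is pseudoeffective.

*Proof of (6).* Let $\xi=\sum x_{jk}dz_{jk}$ be decomposable. The form $\xi\bar\xi$ has $d_{jk}=|x_{jk}|^2$ and $w=x_{12}\bar x_{34}$. The Plücker relation gives

$$|x_{12}x_{34}|\le|x_{13}x_{24}|+|x_{14}x_{23}| .$$

By Cauchy–Schwarz, every sum of such forms satisfies |w| ≤ min(p, q+r).

Conversely, let 0 < |w| ≤ min(p, q+r). Choose $|x_{jk}|^2=d_{jk}|w|/p$ for jk = 12, 34, and $|x_{jk}|^2=d_{jk}|w|/(q+r)$ otherwise. The last display is then an equality. So the phases can be chosen to make ξ decomposable with $x_{12}\bar x_{34}=w$.

Average $\xi\bar\xi$ over the torus {t ∈ U(1)⁴ : t₁t₂ = t₃t₄}. This removes all monomials except the $e_{jk}$, Ω and Ω̄. The result is strongly positive, and α is obtained from it by adding nonnegative multiples of the $e_{jk}$. ∎

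### Type Q

By Proposition 4.1, the class α(1, diag(1,−1,0)) is pseudoeffective. So is its SO(3)-orbit. The hexagon

$$\{m_1+m_2+m_3=0,\ |m_a|\le1\}$$

has the permutations of (1,−1,0) as its vertices. Together with (4), this gives

$$\mathrm{Psef}^2(A)=\mathcal H(A)=\{\alpha(t,M):\ \text{all eigenvalues of }M\text{ lie in }[-t,t]\}.$$

### Type W

If A is simple, every class in N²(A) has the form $t\theta^2/2+w\Omega+\bar w\bar\Omega$. Strong positivity gives |w| ≤ t, and Proposition 4.1 applies.

If A is not simple, let z₁ be the coordinate on the elliptic factor, and put θ′ = e₂+e₃+e₄. Every class in N²(A) has the form

$$a\,e_1\theta'+b\,\theta'^2/2+w\Omega+\bar w\bar\Omega .$$

Strong positivity gives a, b ≥ 0 and |w|² ≤ ab. The classes with |w|² = ab > 0 come from Proposition 4.1 by rescaling the two factors. The others are obtained by adding products of nef divisors.

So Psef²(A) = 𝓗(A) = Strong²(A) in type W. This proves Theorem C(3), and Theorem D for fourfolds with exceptional classes.

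## 6. Fourfolds without exceptional classes

Suppose now that N²(A) is spanned by products of divisors. Let V be the tangent space of A.

The algebra End(A)⊗ℝ is a product of matrix algebras Mₙ(𝔽), with 𝔽 = ℝ, ℂ or ℍ, on which the Rosati involution is conjugate transposition. Accordingly, $V=\bigoplus V_\nu$ and $N^1(A)=\bigoplus N_\nu$, where $N_\nu$ is a space of hermitian forms on $V_\nu$. Since n divides dim $V_\nu$, each block is of one of three kinds.

- **(i)** n = 1. Then $N_\nu$ is spanned by one positive definite form $\theta_\nu$.
- **(ii)** n = dim $V_\nu$ ≥ 2. In suitable coordinates, $N_\nu$ consists of all real symmetric matrices or of all hermitian matrices.
- **(iii)** n = 2 and dim $V_\nu$ = 4.

In case (iii) we must have 𝔽 = ℝ. Indeed, no abelian surface has End⁰ equal to an imaginary quadratic field or a definite quaternion algebra [MZ, 2.2]. And if End⁰(A) were a quaternion division algebra over an imaginary quadratic field, that field would act with even multiplicities. Multiplicities (2,2) are excluded by [MZ, 2.5(ii)], and (4,0) would make A isogenous to a power of an elliptic curve.

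So in case (iii) the pair (V, N¹(A)) is isomorphic to the corresponding pair for the square of a very general abelian surface. For that pair, [DELV, Theorem B] shows that Strong² is the closed cone generated by products of semipositive elements of N¹. This statement depends only on the pair, so Psef²(A) = Strong²(A).

Assume now that all blocks are of kinds (i) and (ii), and let α ∈ Strong²(A). Write

$$\alpha=\sum_{\mu\le\nu}\alpha_{\mu\nu},\qquad \alpha_{\mu\nu}\in N_\mu N_\nu .$$

As a hermitian form on ⋀²V, the class α is semipositive and block diagonal with blocks $\alpha_{\mu\nu}$. So each $\alpha_{\mu\nu}$ is semipositive. We examine these components in turn.

**The components $\alpha_{\nu\nu}$.** For a block of kind (i), the component is a nonnegative multiple of $\theta_\nu^2$. For a block of kind (ii), it is enough to write the component as $\sum\xi_j\bar\xi_j$ with each ξⱼ decomposable, and with real coefficients in the symmetric case. Each term is then a product of two nef divisor classes.

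If n ≤ 3, diagonalization does this, because every 2-form is decomposable. If n = 4 and the block is hermitian, it is the definition of strong positivity.

If n = 4 and the block is symmetric, then α is a semipositive real operator G on ⋀²ℝ⁴. A real 2-form ξ is decomposable exactly when ⟨ξ,∗ξ⟩ = 0. Since N²(A) is spanned by the classes $\xi\bar\xi$ of such forms, tr(G∗) = 0.

The traceless symmetric operator $G^{1/2}*G^{1/2}$ has zero diagonal in some orthonormal basis (xⱼ). The vectors $\xi_j=G^{1/2}x_j$ are then decomposable, and $G=\sum\xi_j\xi_j^{\mathsf T}$, as required.

**The components $\alpha_{\mu\nu}$ with μ ≠ ν.** If one of the blocks, say μ, is of kind (i), then the component is $\theta_\mu\gamma$ with γ ∈ $N_\nu$ semipositive. It is therefore pseudoeffective.

Otherwise both blocks have dimension two, and the component is a semipositive form ρ on ℂ² ⊗ ℂ². We use the Størmer–Woronowicz theorem in the form given in [HHH]: *if ρ and its partial transpose are both semipositive, then $\rho=\sum P_j\otimes Q_j$ with all $P_j,Q_j$ semipositive.*

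Suppose that at least one of the two blocks is symmetric. Then ρ equals its partial transpose in that factor, so the theorem applies. Replacing the matrices in each symmetric factor by their real parts does not change ρ, and keeps them semipositive. So ρ is a sum of products of nef divisor classes.

If both blocks are hermitian, then End(A)⊗ℝ = M₂(ℂ)², which means that A has type S. We have therefore proved Theorem C(2).

Finally, let A have type S and let α ∈ 𝓗(A). In the coordinates of §3, take a ∈ {1,4} and b ∈ {2,3}, and put

$$\sigma=\sum c_{ab}\,dz_adz_b,\qquad \beta=\sum c_{ab}\,dz_ad\bar z_b .$$

Then β ∈ T^{1,1}, and $-\beta\bar\beta$ is the partial transpose of $\sigma\bar\sigma$. Partial transposition preserves the intersection pairing. Writing ρ′ for the partial transpose of ρ, we get

$$\int\rho'\sigma\bar\sigma=-\int\alpha\beta\bar\beta\ge0$$

for all such σ. So ρ′ is semipositive. The theorem applies again and shows that α is pseudoeffective. This completes the proof of Theorem D. ∎
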